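\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Fit}{\textsc{Fit}}
\newcommand{\Regress}{\textsc{Regress}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\gain}{gain}
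\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\poly}{poly}

\title{Subexponential Agnostic Learners for Halfspaces with Bounded Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the running time of agnostically learning halfspaces in $n$ dimensions when nothing is assumed about the distribution of examples. For constant excess error $\eps$, a sample of size $O(n)$ is enough, but to our knowledge no algorithm with running time $2^{o(n)}$ was known, even for majority functions on the Boolean cube. We give such an algorithm. For every constant $\eps$, it learns halfspaces with integer weights of magnitude at most $W$ to error $\OPT+\eps$, under every distribution on labeled points of the cube, in time $2^{O(n^{6/7}\log^2(nW))}$. More generally, it learns arbitrary Boolean functions of a constant number of halfspaces with margin $\gamma$ in $\R^n$ in time $2^{O(n^{6/7}\log^2(n/\gamma))}$.

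The learner is improper. Like the learner of Eden, Glinskih, and Raskhodnikova for convex sets in the plane, it selects a reference hypothesis by dynamic programming on a large sample. Our reference hypotheses are decision trees, some of whose cuts are induced by small samples. We show that for every target, one of these trees cuts most of the data into cells on which each of the target's linear forms is nearly constant or has nearly Gaussian moments. Whether the dependence on the weights can be removed remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

An agnostic learner \cite{Hau92,KSS94} receives examples with arbitrary labels and has to predict almost as well as the best concept in a given class. For halfspaces in $\R^n$, the statistical side of this task is settled: $\Theta(n/\eps^2)$ examples are necessary and sufficient for excess error $\eps$. For constant $\eps$, trying every labeling of such a sample gives a learner with running time $2^{O(n)}$. Polynomial time is ruled out under standard average-case assumptions \cite{Dan16,DKMR22,Tie23}. This leaves a basic question: \emph{can halfspaces be learned agnostically, under every distribution, in time $2^{o(n)}$?}

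Subexponential algorithms are known for several neighboring problems. Kalai, Klivans, Mansour, and Servedio \cite{KKMS08} learn disjunctions agnostically in time $2^{\tilde O(n^{1/2})}$, and Diakonikolas, Kane, and Ren \cite{DKR25} improve this to $2^{\tilde O(n^{1/3})}$. Shalev-Shwartz, Shamir, and Sridharan \cite{SSS11} learn halfspaces with margin $\gamma$ agnostically in time $\poly(n)\cdot2^{\tilde O(1/\gamma)}$, which is of no help once $\gamma\le 1/n$. When the labels are noiseless, Alman, Patel, and Servedio \cite{APS26} learn any function of a constant number of halfspaces in time $2^{\tilde O(\sqrt n)}$. None of these results covers agnostic learning of majority functions, whose margin is about $1/n$. Majorities are in fact a barrier for the standard approach, regression over a fixed set of features: Klivans and Sherstov \cite{KS10} showed that $2^{n^{1-\Omega(1)}}$ features cannot approximate all of them pointwise.

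We answer the question positively for majorities, for halfspaces with polynomially bounded weights, and for halfspaces whose margin is as small as $2^{-n^{0.07}}$. The same learner handles every Boolean function of a constant number of such halfspaces. This includes convex polytopes with a constant number of facets. Our main result is Theorem~\ref{thm:main}, and Table~\ref{table:results} compares it with the best bounds we know of.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Concept class} & \textbf{Prior work} & \textbf{Our results}\\
\hline
Majorities on $\{-1,1\}^n$ & $2^{O(n)}$ & $2^{O(n^{6/7}\log^2 n)}$\\
\hline
Halfspaces with integer weights at most $W$ & $2^{O(n)}$ & $2^{O(n^{6/7}\log^2(nW))}$\\
\hline
Halfspaces in $\R^n$ with margin $\gamma\le1/n$ & $2^{O(n)}$ & $2^{O(n^{6/7}\log^2(1/\gamma))}$\\
\hline
Functions of $k$ such halfspaces & $2^{O(n)}$ & $2^{O(n^{6/7}\log^2(1/\gamma))}$\\
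\hline
\end{tabular}
\caption{Running time of distribution-free agnostic learners, for constant $k$, constant excess error, and constant failure probability.}
\label{table:results}
\end{table}

\subsection{Our Techniques}\label{sec:techniques}

Our use of small samples draws on the method of Eden, Glinskih, and Raskhodnikova \cite{EGR25} for polygons and convex sets in the plane. They let a small sample $N$ induce a family of reference hypotheses, which has to approximate only the optimal concept. They then search this family, by dynamic programming in the case of convex sets, for the member that does best on a large sample $S$. A direct transfer to $\R^n$ fails, because a hyperplane through sample points needs $n$ of them. We instead let tuples of only $n^{6/7}$ points induce \emph{cuts} of the data, and we assemble these cuts, along with cuts of a second kind, into decision trees. We call the part of $S$ that reaches a node a \emph{cell}.

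\paragraph{Making cells regular.}
Put a cell in isotropic position. Call it regular if no subset of non-negligible size has an unusual mean or an unusual second moment. This is a condition on exponentially many subsets, but a small sample $N$ has to expose only one offending subset. Averages of $n^{6/7}$ points of $N$ induce linear and quadratic tests, and one of these tests cuts off an unusual part of the cell. Each such cut lowers the log-determinant of the covariance by much more than the entropy of the cut. Hence a subexponential number of cells covers most of the data.

\paragraph{Finding non-Gaussian directions.}
Let $Z$ be a linear form of the optimal concept, standardized on a regular cell. If the low moments of $Z$ are nearly Gaussian, then thresholds of $Z$ are approximated by polynomials of constant degree, and regression handles the cell. Otherwise $Z$ violates Stein's identity $\E Z^q=(q-1)\E Z^{q-2}$ for some small $q$. Our main lemma turns this violation into a direction that is correlated with $Z$ and comes from a short list.

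We guess sparse, very noisy estimates of the unknown weight vector, at a cost of $\tilde O(n^{5/7})$ bits. On their own, these estimates do no better than exhaustive search. We substitute them into a vector-valued form of Stein's identity. The terms that carry most of the noise cancel, and regularity bounds the rest. The resulting direction has correlation $\Omega(n^{-1/14})$ with $Z$. Slicing the cell along it reduces the variance of $Z$ by an $\Omega(n^{-1/7})$ fraction. After $O(n^{1/7}\log(n/\gamma))$ slicings the variance is far below the squared margin, and the halfspace is essentially constant on the cell.

The learner does not know which guess is right. It tries all of them and keeps the subtree with the fewest mistakes.

\subsection{Implications for Boolean Halfspaces}\label{sec:implications}

Our main theorem compares the learner with the best concept whose low-margin examples are counted as mistakes. On the Boolean cube, bounded integer weights leave no such examples.

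\begin{corollary}\label{cor:cube}
Fix $k$ and $\eps$. Boolean functions of $k$ halfspaces on $\{-1,1\}^n$ with integer weights of magnitude at most $W$ are agnostically learnable to error $\OPT+\eps$, under every distribution, in time $2^{O(n^{6/7}\log^2(nW))}$.
\end{corollary}
\begin{proof}
We may take all thresholds to be half-integers. Scale the cube into the unit ball, and scale each nonzero weight vector to unit length. Every point is then at distance at least $1/(2nW)$ from each hyperplane. Apply Theorem~\ref{thm:main} with $\gamma=1/(3nW)$.
\end{proof}

The margin also plays no role for a distribution on the unit ball that gives probability at most $\eps/k$ to every slab of width $2\gamma$. If this holds with $\gamma=2^{-n^{0.07}}$, then our learner competes with all functions of $k$ halfspaces, up to error $2\eps$, in time $2^{o(n)}$.

\subsection{Open problems and future directions}

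We do not settle the question for halfspaces with unrestricted weights. Our bound is subexponential only when $\log(1/\gamma)=o(n^{1/14})$, while some halfspaces on the cube need weights with $\Theta(n\log n)$ bits. The running time is also doubly exponential in $\poly(k/\eps)$, and we do not know whether this can be avoided. The exponent $6/7$ comes from balancing our two kinds of cuts. It would be interesting to lower it to $1/2$, which is known for noiseless labels. Finally, our learner is improper, so unlike the learners of \cite{EGR25} it does not directly yield a tolerant tester.

\subsection{Related Work}\label{sec:related}

Proper agnostic learning of halfspaces is NP-hard \cite{GR09,FGKP09}. For noiseless labels, Patel and Vempala \cite{PV26} study the complexity of learning intersections of halfspaces with a margin. The agnostic result closest to ours is the learner for disjunctions in \cite{DKR25}, which also beats regression over fixed features by partitioning the domain according to the data. It relies on the fact that one negative example rules out many variables, which is special to disjunctions.

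Several of our ingredients come from earlier work.
\begin{itemize}
\item The use of separate samples to generate and to evaluate candidates, which we adapt from \cite{EGR25} for our sample-induced tests, appears in Matheny et al.~\cite{MSZWP16}.
\item That Gaussian moments make thresholds approximable by polynomials underlies \cite{DGJSV10,KKM13} and testable learning \cite{RV23,GKK23}.
\item Determinant potentials were used for outlier removal by Dunagan and Vempala \cite{DV04}. Eldan \cite{Eld20} trades entropy for control of the covariance when decomposing a measure.
\item Our vector form of Stein's identity is the statistic that Blanchard et al.~\cite{BKSSM06} introduced for non-Gaussian component analysis.
\item Replacing a mean by a short empirical average is Maurey's method \cite{Pis81}.
\item Blanc, Lange, Malik, and Tan \cite{BLMT23} lift distribution-specific learners by decomposing the distribution with a decision tree, assuming that it has a shallow decomposition.
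\end{itemize}
The new step is Lemma~\ref{lem:direction}, together with the observation that an arbitrary distribution can be made regular enough for it at subexponential cost.

\section{Preliminaries}\label{sec:prelims}

We write $\|\cdot\|$ for the Euclidean norm of a vector and for the Frobenius norm of a matrix or tensor, and $\ip\cdot\cdot$ for the corresponding inner product. We set $\sign(0)=1$. Running times refer to the real RAM with square roots.

\subsection{Agnostic Learning with a Margin}

An example is a pair $(x,y)$ with $x\in\R^n$, $\|x\|\le1$, and $y\in\{-1,1\}$. For a distribution $\cD$ on examples, $\err_\cD(h)=\Pr_{(x,y)\sim\cD}[h(x)\ne y]$. We identify a multiset of examples with the uniform distribution on it.

\begin{definition}[Functions of $k$ halfspaces, margin error]
A \emph{function of $k$ halfspaces} is given by unit vectors $w_1,\dots,w_k$, real numbers $\theta_1,\dots,\theta_k$, and a function $f:\{-1,1\}^k\to\{-1,1\}$. Its value at $x$ is
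\[
c(x)=f\big(\sign(\ip{w_1}{x}-\theta_1),\dots,\sign(\ip{w_k}{x}-\theta_k)\big).
\]
Its \emph{$\gamma$-margin error} is
\[
\err^\gamma_\cD(c)=\Pr_{(x,y)\sim\cD}\big[c(x)\ne y\ \text{ or }\ |\ip{w_i}{x}-\theta_i|\le\gamma\text{ for some }i\big].
\]
We let $\OPT_\gamma$ be the infimum of $\err^\gamma_\cD(c)$ over all such $c$.
\end{definition}

\subsection{Polynomial Approximation}

\begin{fact}[\cite{KKMS08}]\label{fact:threshold}
For every real function $P$ and every finite multiset $C$ of examples, some threshold $t$ satisfies $\err_C(\sign(P-t))\le\frac12\E_C|P(x)-y|$.
\end{fact}
Indeed, a uniformly random $t\in[-1,1]$ achieves this in expectation. The best $t$ is found by sorting.

\begin{fact}[{\cite[Lemma 5]{Vaa85}}]\label{fact:vaaler}
Let $\Omega(z)=(\sin(\pi z)/(\pi z))^2$. There is an odd entire function $H$ of exponential type $2\pi$ such that $H(z)\in[-1,1]$ and $|\sign(z)-H(z)|\le\Omega(z)$ for all real $z$.
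\end{fact}
The function $\Omega$ also has type $2\pi$. On the real line it takes values in $[0,1]$ and has integral $1$.

\begin{fact}[Bernstein's inequality {\cite[Chapter 11]{Boa54}}]\label{fact:bernstein}
If an entire function of exponential type at most $\lambda$ is bounded by $1$ on the real line, then its $l$-th derivative is bounded by $\lambda^l$ there.
\end{fact}

\subsection{Uniform Convergence}

A \emph{degree-$d$ tree} is a binary decision tree in which every test and every leaf is the sign of a polynomial of degree at most $d$. Signs of such polynomials have VC-dimension at most $(n+1)^d$. By Sauer's lemma, degree-$d$ trees with at most $T$ nodes therefore label $s$ points in at most $4^T(s+1)^{(n+1)^dT}$ ways, so their VC-dimension is $\poly(T,n^d)$. The uniform convergence theorem \cite[Theorem 6.8]{SB14} gives the following.

\begin{fact}\label{fact:uc}
Let $S$ consist of $\poly(T,n^d,1/\eps)$ independent examples from $\cD$. With probability at least $0.9$, every degree-$d$ tree $h$ with at most $T$ nodes satisfies $|\err_S(h)-\err_\cD(h)|\le\eps$.
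\end{fact}

\section{Agnostic Learner and Approximate ERM for Functions of Halfspaces}\label{sec:main}

\begin{theorem}\label{thm:main}
For all $n,k\ge1$ and $\gamma,\eps,\delta\in(0,\frac12]$, there is an algorithm that, given examples from an arbitrary distribution $\cD$, outputs with probability at least $1-\delta$ a hypothesis $h$ with $\err_\cD(h)\le\OPT_\gamma+\eps$. Its running time and sample complexity are at most
\[
\exp\Big(C_{k,\eps}\cdot n^{6/7}\ln^2\frac n\gamma\Big)\cdot\ln^2\frac2\delta,
\qquad\text{where}\quad C_{k,\eps}=\exp\Big(O\Big(\frac{k^4}{\eps^2}\ln\frac{2k}{\eps}\Big)\Big).
\]
\end{theorem}

We first give an approximate empirical risk minimizer (ERM) that outputs a small tree. In Section~\ref{sec:amplify}, we derive Theorem~\ref{thm:main} from it.

\paragraph{Parameters.}
The following quantities depend only on $k$ and $\eps$:
\[
\kappa=\frac\eps k,\qquad d=2\Big\lceil\frac{108k^4}{\eps^2}\Big\rceil,\qquad
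\eta=\frac{\kappa\, e^{-2\pi/\kappa}}{d!},\qquad \Lambda=\frac{81d^2\,2^d\,d!}{\eta}.
\]
Note that $\ln\Lambda=O(d\ln d)$. Throughout this section we assume $n\ge\Lambda$ and $\gamma\le1/n$, and we write $L=\ln(n/\gamma)$. Define
\begin{gather*}
\tau=n^{1/14},\qquad a=\lceil n^{5/14}\rceil,\qquad b=\sqrt6\,n^{2/7},\qquad r=\lceil n^{6/7}\rceil,\qquad \alpha=\frac1{4\Lambda\tau},\\
\sigma_0=\gamma\sqrt\kappa,\qquad \xi=(\alpha\sigma_0)^2,\qquad M=\frac2{\sqrt\xi},\qquad p_1=M^{-5d},\qquad p_0=p_1M^{-5}.
\end{gather*}
Then $M\ge n$ and $\ln M=O(L)$. Since $n\ge\Lambda\ge216!$, we also have
\begin{equation}\label{eq:params}
\tau\le b\le a,\qquad 11a\le\sqrt n\le a^2,\qquad 4\tau^2\le\sqrt n,\qquad b^2=6\tau\sqrt n,\qquad \frac{b\sqrt n}{a^2}\le\sqrt6\,\tau .
\end{equation}

\begin{theorem}\label{thm:erm}
Given any multiset $S$ of examples, Algorithm~\ref{alg:fit} outputs a degree-$d$ tree $h$ with at most $\exp(\Lambda^{O(1)}n^{6/7}L^2)$ nodes, in time $\poly(|S|)\cdot\exp(\Lambda^{O(1)}n^{6/7}L^2)$. With probability at least $0.9$, every function $c$ of $k$ halfspaces satisfies $\err_S(h)\le\err^\gamma_S(c)+6\eps$.
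\end{theorem}

We now define the objects that the algorithm uses.

\begin{definition}[Cells]
A \emph{cell} is a nonempty sub-multiset $C$ of $S$, and $\mass(C)=|C|/|S|$. Let $m_C$ and $A_C$ be the mean and the covariance matrix of the points of $C$. Fix a square matrix $W_C$ with $W_C^\top W_C=(A_C+\xi I)^{-1}$, and set
\[
Y=Y(x)=W_C(x-m_C),\qquad \Sigma=\E_C[YY^\top],\qquad \Psi=\Psi(x)=YY^\top-\Sigma .
\]
\end{definition}
When the cell is clear from context, expectations and probabilities are over a uniform element of it. We have $\E Y=0$, $\E\Psi=0$, and $0\preceq\Sigma=I-\xi W_CW_C^\top\preceq I$. Also $\|Y\|\le M$ and $\|\Psi\|\le2M^2$.

\begin{definition}[Induced tests]\label{def:tests}
The \emph{linear test} of a nonzero vector $G$ is the condition $\ip{G}{Y}\ge\tau\|G\|$. The \emph{quadratic test} of a nonzero matrix $G$ is the condition $\ip{G}{\Psi}\ge4\tau^2\|G\|$. The tests \emph{induced} by a sample $N$ of $C$ are:
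\begin{itemize}
\item the quadratic test of $I$;
\item for every $r$-tuple $x_1,\dots,x_r$ from $N$, the linear test of $\frac1r\sum_lY(x_l)$ and the quadratic test of $\frac1r\sum_l\Psi(x_l)$, whenever these are nonzero.
\end{itemize}
A test is \emph{heavy} if at least a $p_0$ fraction of $C$ passes it.
\end{definition}

\begin{definition}[Reference directions, slices]\label{def:directions}
Let $\cU$ be the set of vectors in $[-2,2]^n$ that have at most $42a^2$ nonzero entries, all of them multiples of $1/a$. Let $\cI$ be the set of all tuples $(u_1,\dots,u_{q-1})$ from $\cU$ with $3\le q\le d$. For any vectors $u_1,\dots,u_{q-1}$, define
\begin{equation}\label{eq:stein}
v(u_1,\dots,u_{q-1})=\E\Big[\prod_{l}\ip{u_l}{Y}\cdot Y\Big]-\sum_{l}\E\Big[\prod_{l'\ne l}\ip{u_{l'}}{Y}\Big]\cdot\Sigma u_l .
\end{equation}
The \emph{reference directions} of $C$ are the nonzero values of $v$ on $\cI$. The \emph{slices} of $C$ along a direction $v$ are the nonempty level sets in $C$ of $\big\lfloor 2\ip vY/(\alpha\|v\|)\big\rfloor$.
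\end{definition}
There are at most $4M/\alpha+2\le M^2$ slices, so fewer than $M^2$ linear threshold tests separate them. Also, $\ln|\cI|=O(da^2\ln n)$.

The procedure $\Regress(C)$ minimizes $\E_C|P(x)-y|$, up to an additive $\eps$, over polynomials $P$ of degree at most $d$ whose coefficient vector has norm at most $M^{2d}$. It returns $\sign(P-t)$ for the best threshold $t$. Projected subgradient descent does this in time $\poly(|C|,M^d)$.

Finally, we set the budgets
\begin{gather*}
J=\Big\lceil\frac{32k\ln(1+\sigma_0^{-2})}{\alpha^2\eps}\Big\rceil,\qquad
K=\frac1\eps\Big(\frac n{\tau^2}\ln\Big(1+\frac1\xi\Big)\ln\frac e{p_0}+2J\ln M\Big),\\
Q=\frac{3(J+1)|\cI|^Je^K}{p_0},\qquad R=\lceil4M^4\ln(100Q)\rceil .
\end{gather*}
We have $J=\Lambda^{O(1)}n^{1/7}L$, and both $K$ and $\ln Q$ are at most $\Lambda^{O(1)}n^{6/7}L^2$.

\begin{algo}[Approximate ERM]\label{alg:fit}
Return $\Fit(S,J)$, where $\Fit(C,j)$ works as follows.
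\begin{enumerate}
\item If $\mass(C)<e^{-K}$, return a constant leaf.
\item Draw a sample $N$ of $\lceil2rR/p_1\rceil$ elements of $C$, uniformly and independently. If some test induced by $N$ is heavy, pick one and let $C'$ be the part of $C$ that passes it. Return the tree with this test at the root and with subtrees $\Fit(C',j)$ and $\Fit(C\setminus C',j)$.
\item Otherwise, form the candidates below and return one with the fewest mistakes on $C$.
\begin{enumerate}
\item The leaf $\Regress(C)$.
\item If $j>0$, then for each tuple in $\cI$ that gives a nonzero direction $v$: the tree that separates the slices along $v$ and uses $\Fit(C',j-1)$ on each slice $C'$.
\end{enumerate}
\end{enumerate}
\end{algo}

The analysis has four parts. Section~\ref{sec:regular} shows that Step 2 is cheap and that the cells that reach Step 3 are regular. Section~\ref{sec:direction} shows that slicing makes progress on any linear form that is not yet nearly constant or nearly Gaussian. Section~\ref{sec:leaves} analyzes the leaves, and Section~\ref{sec:proof-erm} combines these results.

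\subsection{Small Samples Make Cells Regular}\label{sec:regular}

We measure progress with the potential
\[
\Phi(C)=\ln\det(I+A_C/\xi)\in\big[0,\;n\ln(1+1/\xi)\big].
\]
If $C$ is partitioned into cells $C_i$ of relative sizes $\pi_i$, the \emph{gain} of the partition is $\Phi(C)-\sum_i\pi_i\Phi(C_i)$, and its \emph{entropy} is $\sum_i\pi_i\ln(1/\pi_i)$.

\begin{lemma}\label{lem:gain}
Every partition has nonnegative gain. A heavy test splits $C$ into two parts of relative size at least $p_0$ each, and the entropy of this partition is at most $\tau^{-2}\ln(e/p_0)$ times its gain.
\end{lemma}
\begin{proof}
Throughout, $Y$, $\Sigma$, and $\Psi$ refer to $C$. Put $\mu_i=\E_{C_i}Y$ and $B_i=I+\E_{C_i}\Psi$. Then
\[
B_i-\mu_i\mu_i^\top=W_C(A_{C_i}+\xi I)W_C^\top\succ0,
\]
so $\Phi(C_i)-\Phi(C)=\ln\det(B_i-\mu_i\mu_i^\top)$. Since $\sum_i\pi_iB_i=I$, the gain equals $\sum_i\pi_iD_i$, where
\[
D_i=\tr B_i-n-\ln\det(B_i-\mu_i\mu_i^\top).
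\]
Every positive definite $n\times n$ matrix $B$ satisfies $\tr B-n-\ln\det B\ge0$. Taking $B=B_i-\mu_i\mu_i^\top$ gives $D_i\ge\|\mu_i\|^2\ge0$.

Next, let $1+z_1,\dots,1+z_n$ be the eigenvalues of $B_i$, and let $F=\|\E_{C_i}\Psi\|$, so that $F^2=\sum_lz_l^2$. Suppose $F\ge1$. Since $\det(B_i-\mu_i\mu_i^\top)\le\det B_i$,
\[
D_i\ge\sum_l\big(z_l-\ln(1+z_l)\big)\ge\frac14\sum_l\min(z_l^2,|z_l|)\ge\frac14\sum_l\frac{z_l^2}F=\frac F4 .
\]

Now let $C_1$ be the part that passes a heavy test, and let $p=\pi_1\ge p_0$. For a linear test $\|\mu_1\|\ge\tau$, and for a quadratic test $\|\E_{C_1}\Psi\|\ge4\tau^2$. In both cases $D_1\ge\tau^2$, so the gain is at least $p\tau^2$. The entropy is at most $p\ln(e/p)\le p\ln(e/p_0)$.

Finally, the statistic $\ip GY/\|G\|$ or $\ip G\Psi/\|G\|$ used by the test has mean $0$. It is at least $1$ on $C_1$ and at least $-2M^2$ everywhere. Thus $p\le2M^2(1-p)$, which gives $1-p\ge p_0$.
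\end{proof}

\begin{definition}[Regular cell]\label{def:regular}
A cell $C$ is \emph{regular} if $\Pr[\|Y\|^2>2n]\le p_0$ and every function $\varphi:C\to[0,1]$ with $\E\varphi\ge p_1$ satisfies
\[
\|\E[\varphi Y]\|\le4\tau\,\E\varphi\qquad\text{and}\qquad\|\E[\varphi\Psi]\|\le11a\,\E\varphi .
\]
\end{definition}

\begin{lemma}\label{lem:witness}
If $C$ is not regular, then with probability at least $1-\frac1{50Q}$, the sample $N$ drawn in Step 2 induces a heavy test.
\end{lemma}
\begin{proof}
By \eqref{eq:params}, every point with $\|Y\|^2>2n$ passes the quadratic test of $I$. So we may assume $\Pr[\|Y\|^2>2n]\le p_0$. Fix one function $\varphi$ that violates Definition~\ref{def:regular}, and let $\nu$ be the distribution on $C$ proportional to $\varphi$. A set of relative size at most $p_0$ has $\nu$-probability at most $p_0/p_1=M^{-5}$. Hence $\E_\nu\|Y\|^2\le3n$ and $\E_\nu\|\Psi\|^2\le10n^2$.

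If $\varphi$ violates the first inequality, let $(\Theta,t,V)=(Y,\tau,3n)$. Otherwise, let $(\Theta,t,V)=(\Psi,4\tau^2,10n^2)$. Put $\mu=\E_\nu\Theta$. Then $\|\mu\|>4\tau$ in the first case and $\|\mu\|>11a$ in the second. In both cases, $r\ge n^{6/7}$ gives
\[
2t\|\mu\|\le\tfrac12\|\mu\|^2\qquad\text{and}\qquad 2t\sqrt{V/r}\le\tfrac14\|\mu\|^2 .
\]
Let $G$ be the average of $\Theta$ over $r$ independent draws from $\nu$. Then $\E G=\mu$ and $\E\|G\|\le\|\mu\|+\sqrt{V/r}$, so
\[
\E\big[\ip G\mu-2t\|G\|\big]\ge\tfrac14\|\mu\|^2\ge1 .
\]
The quantity in brackets never exceeds $4M^4$, so it is positive with probability at least $1/(4M^4)$. When it is positive, $G\ne0$ and $\E_\nu\ip G\Theta/\|G\|>2t$. The test of $G$ is then heavy, since otherwise this expectation would be at most $t+2M^2\cdot M^{-5}<2t$.

For the analysis, mark each element of $N$ independently with probability given by $\varphi$. The marked elements are independent draws from $\nu$, and their expected number is at least $2rR$. By the Chernoff bound, there are at least $rR$ of them except with probability $e^{-rR/4}\le1/(100Q)$. Split the first $rR$ into $R$ tuples. The probability that none of these induces a heavy test is at most $(1-1/(4M^4))^R\le1/(100Q)$.
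\end{proof}

We use regularity through the following bounds on weighted moment tensors.

\begin{claim}\label{claim:tensors}
Let $C$ be regular, let $g:C\to[-M^d,M^d]$, and put $\bar g=1+\E|g|$. Then
\begin{enumerate}
\item $\|\E[gY]\|\le4\tau\bar g$ and $\|\E[g\Psi]\|\le11a\bar g$;
\item $\|\E[gY^{\otimes t}]\|\le3\bar g\sqrt n\,b^{t-2}$ for $2\le t\le d$;
\item $\|\E[gY^{\otimes t}]\|\le4\bar g\,b^t$ for $0\le t\le d$.
\end{enumerate}
\end{claim}
\begin{proof}
For item 1, apply Definition~\ref{def:regular} to the positive and negative parts of $g/M^d$. A part with mean below $p_1$ contributes at most $p_1M^d\cdot2M^2\le\frac12$ to either norm.

For item 2, fix a vector $y\ne0$. The event $\ip yY>4\tau\|y\|$ has probability less than $p_1$, since otherwise its indicator would violate Definition~\ref{def:regular}. The same holds for $-y$. Let $(g',Y')$ be an independent copy of $(g,Y)$. Because $4\tau\sqrt{2n}\le b^2$, we get $\Pr[|\ip Y{Y'}|>b^2]\le2p_1+p_0\le3p_1$. Therefore
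\begin{align*}
\|\E[gY^{\otimes t}]\|^2=\E\big[gg'\ip Y{Y'}^t\big]
&\le b^{2(t-2)}\,\E\big[|g||g'|\ip Y{Y'}^2\big]+3p_1M^{4d}\\
&\le b^{2(t-2)}\,\big\|\E[|g|YY^\top]\big\|^2+1 .
\end{align*}
By item 1 applied to $|g|$ and by \eqref{eq:params}, $\|\E[|g|YY^\top]\|\le\bar g\|\Sigma\|+11a\bar g\le2\bar g\sqrt n$. This proves item 2.

Item 3 is trivial for $t=0$. For $t\ge1$ it follows from items 1 and 2, since $\tau\le b$ and $\sqrt n\le b^2$.
\end{proof}

\subsection{A Good Reference Direction}\label{sec:direction}

For a unit vector $w$, let $\sigma_C^2(w)=w^\top A_Cw$. If $\sigma_C(w)>0$, define
\[
Z=\frac{\ip w{x-m_C}}{\sigma_C(w)}\qquad\text{and}\qquad \Delta_q=\E Z^q-(q-1)\E Z^{q-2}\quad(q\ge3).
\]
For a standard Gaussian, all $\Delta_q$ vanish.

\begin{definition}[Settled vector]
A unit vector $w$ is \emph{settled} in $C$ if $\sigma_C(w)<\sigma_0$, or if $|\Delta_q|\le\eta$ for all $3\le q\le d$.
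\end{definition}

Let $Z_*$ be a standard Gaussian and let $e_i=\E Z^i-\E Z_*^i$. Then $e_0=e_1=e_2=0$ and $e_i=\Delta_i+(i-1)e_{i-2}$. By induction, for every $q\le d$,
\begin{equation}\label{eq:moments}
|\Delta_i|\le\eta\text{ for all }3\le i\le q\quad\Longrightarrow\quad |e_i|\le i!\,\eta\le\kappa e^{-2\pi/\kappa}\text{ for all }i\le q .
\end{equation}

The next lemma is the core of the analysis.

\begin{lemma}\label{lem:direction}
Suppose that $C$ is regular and that $w$ is not settled in $C$. Then there is a reference direction whose slices $C_i$, of relative sizes $\pi_i$, satisfy
\[
\sum_i\pi_i\,\sigma^2_{C_i}(w)\le\Big(1-\frac{\alpha^2}{16}\Big)\sigma_C^2(w).
\]
\end{lemma}

Its proof uses the fact that every short vector has an unbiased estimate that usually lies in $\cU$.

\begin{claim}\label{claim:sparse}
If $\|\omega\|^2\le2$, then there is a random vector $u$ with $\E u=\omega$, $\Cov(u)\preceq a^{-2}I$, and $\Pr[u\notin\cU]\le2^{-42a^2}$.
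\end{claim}
\begin{proof}
We choose the coordinates independently. If $\omega_i=0$, set $u_i=0$. If $|\omega_i|\ge1/a$, round $\omega_i$ without bias to one of the two nearest multiples of $1/a$. Otherwise, let
\[
\lambda_i=\frac1a\Big\lfloor\min\Big(a,\frac1{a|\omega_i|}\Big)\Big\rfloor\ge\frac1a,
\]
and set $u_i=\sign(\omega_i)\lambda_i$ with probability $|\omega_i|/\lambda_i$ and $u_i=0$ otherwise. In this last case $\Var u_i\le|\omega_i|\lambda_i\le a^{-2}$.

In all cases $u_i$ is a multiple of $1/a$ in $[-2,2]$, with mean $\omega_i$ and variance at most $a^{-2}$. Moreover, $\Pr[u_i\ne0]\le2|\omega_i|+2a^2\omega_i^2$. So the expected number of nonzero entries is at most $2\sqrt{2n}+4a^2\le7a^2$. By the Chernoff bound, a sum of independent indicators reaches a value $s$ that is at least six times its mean with probability at most $2^{-s}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:direction}]
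Write $\sigma=\sigma_C(w)\ge\sigma_0$, and note that $|Z|\le2/\sigma_0\le M$. Put $\omega=(W_C^\top)^{-1}w/\sigma$, so that $Z=\ip\omega Y$. Then
\[
\omega^\top\Sigma\omega=1,\qquad \|\omega\|^2=1+\xi/\sigma^2\le1+\alpha^2 .
\]
Since $0\preceq\Sigma\preceq I$, it follows that
\begin{equation}\label{eq:omega}
\|\Sigma\omega\|\le1,\qquad \|\omega-\Sigma\omega\|^2\le\omega^\top(I-\Sigma)\omega\le\alpha^2 .
\end{equation}

Let $q\le d$ be the smallest index with $|\Delta_q|>\eta$, and put $m=1+\max_{0\le i<q}\E|Z|^i$. By \eqref{eq:moments}, every even moment of $Z$ of order below $q$ is at most $d!$. If $q$ is odd, this gives $m\le1+d!$. If $q$ is even, then $m\le1+\E Z^q\le1+|\Delta_q|+d\cdot d!$. In both cases
\begin{equation}\label{eq:m}
m\le\frac{3d\cdot d!}{\eta}\,|\Delta_q| .
\end{equation}

\emph{The signal.} Let $u_1,\dots,u_{q-1}$ be independent copies of the vector from Claim~\ref{claim:sparse}, and write $u_l=\omega+g_l$. Let $v=v(u_1,\dots,u_{q-1})$. We use $\E_u$ for expectation over these vectors. The map \eqref{eq:stein} is multilinear, so
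\begin{equation}\label{eq:signal}
\E_u\ip v\omega=\ip{v(\omega,\dots,\omega)}{\omega}=\E Z^q-(q-1)\E Z^{q-2}=\Delta_q .
\end{equation}

\emph{The noise.} By multilinearity, $v=\sum_Av_A$, where $A$ ranges over the subsets of $\{1,\dots,q-1\}$, and $v_A$ has $g_l$ in each slot $l\in A$ and $\omega$ in the other slots. With $t=|A|$ and $i=q-1-t$,
\begin{equation}\label{eq:vA}
v_A=\E\Big[Z^i\prod_{l\in A}\ip{g_l}Y\,Y\Big]
-\sum_{l\in A}\E\Big[Z^i\prod_{l'\in A\setminus\{l\}}\ip{g_{l'}}Y\Big]\Sigma g_l
-i\,\E\Big[Z^{i-1}\prod_{l\in A}\ip{g_l}Y\Big]\Sigma\omega ,
\end{equation}
where the last term is absent if $i=0$. The $g_l$ are independent and centered, with covariance at most $a^{-2}I$. Hence contracting a tensor $T$ with $t$ of them gives a vector of mean square norm at most $a^{-2t}\|T\|^2$.

We bound $\|v_A\|_2:=(\E_u\|v_A\|^2)^{1/2}$ using Claim~\ref{claim:tensors} with $g$ a power of $Z$, for which $\bar g\le m$.
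\begin{itemize}
\item If $t=0$, then $\|v_A\|_2\le4\tau m+dm$.
\item If $t=1$, say $A=\{l\}$, the first two terms of \eqref{eq:vA} combine into $\E[Z^i\Psi]\,g_l$. This is the cancellation for which \eqref{eq:stein} is designed. We get $\|v_A\|_2\le(11am+4d\tau m)/a\le(11+4d)m$.
\item If $t\ge2$, we bound the first term by item 2 of the claim and the other two by item 3. Using $\|\Sigma\|\le\sqrt n$ and \eqref{eq:params},
\[
\|v_A\|_2\le\frac{3m\sqrt n\,b^{t-1}+4tm\sqrt n\,b^{t-1}+4dm\,b^t}{a^t}
\le11dm\cdot\frac{b\sqrt n}{a^2}\Big(\frac ba\Big)^{t-2}\le27dm\tau .
\]
\end{itemize}
Thus $\|v_A\|_2\le27dm\tau$ for every $A$. Summing over $A$ and using \eqref{eq:m},
\begin{equation}\label{eq:noise}
(\E_u\|v\|^2)^{1/2}\le27d\,2^dm\tau\le\Lambda\tau|\Delta_q|=\frac{|\Delta_q|}{4\alpha}.
\end{equation}

\emph{A good outcome.} Let $\mathcal E$ be the event that all $u_l$ lie in $\cU$. It fails with probability at most $d\,2^{-42a^2}\le\alpha^2$. By \eqref{eq:signal}, \eqref{eq:noise}, the bound $\|\omega\|\le\sqrt2$, and the Cauchy--Schwarz inequality,
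\[
\E_u\Big[\big(\sign(\Delta_q)\ip v\omega-2\alpha\|v\|\big)\mathbf 1_{\mathcal E}\Big]
\ge|\Delta_q|-\sqrt2\cdot\frac{|\Delta_q|}{4\alpha}\cdot\alpha-\frac{|\Delta_q|}2>0 .
\]
So some reference direction $v$ satisfies $|\ip v\omega|>2\alpha\|v\|$.

\emph{Slicing.} Let $V=\ip vY/\|v\|$. Then $\Var V\le1$, and by \eqref{eq:omega}, $|\Cov(V,Z)|=|\ip v{\Sigma\omega}|/\|v\|\ge\alpha$. The slices are the level sets of $V'=\frac\alpha2\lfloor2V/\alpha\rfloor$. Since $|V-V'|\le\alpha/2$, we have $|\Cov(V',Z)|\ge\alpha/2$ and $\Var V'\le4$. Hence
\[
\Var\big(\E[Z\mid V']\big)\ge\frac{\Cov(V',Z)^2}{\Var V'}\ge\frac{\alpha^2}{16},
\]
and the lemma follows from the law of total variance.
\end{proof}

\subsection{Regression is Accurate on Settled Cells}\label{sec:leaves}

\begin{lemma}\label{lem:leaf}
Let $c$ be a function of $k$ halfspaces whose vectors $w_1,\dots,w_k$ are all settled in $C$. Then $\err_C(\Regress(C))\le\err_C^\gamma(c)+4\eps$.
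\end{lemma}
\begin{proof}
For each $i$ with $\sigma_C(w_i)<\sigma_0$, replace the $i$-th halfspace by the constant $\sign(\ip{w_i}{m_C}-\theta_i)$. Call the resulting function $\tilde c$. At a point with $|\ip{w_i}x-\theta_i|>\gamma$, the replacement changes the value of that halfspace only if $|\ip{w_i}{x-m_C}|>\gamma$. By Chebyshev's inequality, this has probability at most $\sigma_0^2/\gamma^2=\kappa$. Therefore
\begin{equation}\label{eq:freeze}
\err_C(\tilde c)\le\err_C^\gamma(c)+\eps .
\end{equation}

Each remaining halfspace has the form $\sign(Z_i-t_i)$, where $Z_i$ satisfies the conclusion of \eqref{eq:moments} up to order $d$. Let $\mathbf Z$ be the vector of these $Z_i$. Let $F$ be the multilinear extension of the Boolean function that combines these halfspaces into $\tilde c$. On the cube with sides $[-1,1]$, both $F$ and its first partial derivatives are bounded by $1$. With $H$ and $\Omega$ from Fact~\ref{fact:vaaler}, put $\Theta(z)=F\big((H((z_i-t_i)/\kappa))_i\big)$. Then
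\begin{equation}\label{eq:smooth}
|\tilde c(x)-\Theta(\mathbf Z)|\le\sum_i\Omega\big((Z_i-t_i)/\kappa\big).
\end{equation}

Let $P$ be the Taylor polynomial of $\Theta$ at $0$ of degree $d-1$. For fixed $z$, the function $s\mapsto\Theta(sz)$ has exponential type at most $2\pi\|z\|_1/\kappa$ and is bounded by $1$ on the real line. By Fact~\ref{fact:bernstein}, $|\Theta(z)-P(z)|\le(2\pi\|z\|_1/\kappa)^d/d!$. Since $d$ is even, \eqref{eq:moments} gives
\[
\E\|\mathbf Z\|_1^d\le k^d\cdot2\,\E Z_*^d=\frac{2k^d\,d!}{2^{d/2}(d/2)!}.
\]
By the choice of $d$,
\begin{equation}\label{eq:taylor}
\E|\Theta(\mathbf Z)-P(\mathbf Z)|\le\frac{2\,(2\pi^2k^2/\kappa^2)^{d/2}}{(d/2)!}
\le2\Big(\frac{4\pi^2ek^2}{\kappa^2d}\Big)^{d/2}\le2^{1-d/2}\le\kappa .
\end{equation}

The same estimate shows that $z\mapsto\Omega((z-t_i)/\kappa)$ differs from its Taylor polynomial of degree $d-1$ by at most $\kappa$ in mean absolute value, both under $Z_i$ and under $Z_*$. The coefficients of that polynomial have absolute sum at most $e^{2\pi/\kappa}$. So by \eqref{eq:moments}, its means under $Z_i$ and $Z_*$ differ by at most $\kappa$. Finally, $\E\,\Omega((Z_*-t_i)/\kappa)\le\kappa$, because $\Omega$ has integral $1$ and the Gaussian density is below $1$. Hence $\E\,\Omega((Z_i-t_i)/\kappa)\le4\kappa$. With \eqref{eq:smooth} and \eqref{eq:taylor}, we get
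\[
\E|\tilde c(x)-P(\mathbf Z)|\le4k\kappa+\kappa\le5\eps .
\]

Applying Fact~\ref{fact:bernstein} in each variable shows that the coefficients of $P$ have absolute sum at most $e^{2\pi k/\kappa}\le e^d$. Each $Z_i$ is an affine function of $x$ whose coefficients have absolute sum at most $(\sqrt n+1)/\sigma_0\le M^2/e$. Thus $P(\mathbf Z)$, viewed as a polynomial in $x$, is feasible for $\Regress$. By Fact~\ref{fact:threshold},
\[
\err_C(\Regress(C))\le\tfrac12\big(\E|P(\mathbf Z)-y|+\eps\big)\le\err_C(\tilde c)+3\eps .
\]
Together with \eqref{eq:freeze}, this proves the lemma.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:erm}}\label{sec:proof-erm}

\begin{proof}
\textbf{Size and running time.}
The \emph{history} of a call to $\Fit$ is the sequence of tuples from $\cI$ used by its ancestors in Step 3(b). There are at most $(J+1)|\cI|^J$ histories. Fix one of them. By induction on its length, the calls with this history form a forest under the splits of Step 2, and the roots of this forest are disjoint cells.

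By Lemma~\ref{lem:gain}, each leaf of the forest that was created by a split has mass at least $p_0e^{-K}$. So there are at most $e^K/p_0$ splits. At most $e^K$ calls of the forest reach Step 3, and each creates at most $M^2$ roots for any one extension of the history. Each history thus has at most $M^2e^K+2e^K/p_0\le3e^K/p_0$ calls, and the total number of calls is at most $Q$.

The same count applies to the calls that appear in the output tree, grouped by the number of slicings above them. Hence the output has $O((J+1)e^K/p_0)$ nodes.

Since $|N|=M^{O(d)}$, a call examines at most $2|N|^r+1=\exp(O(dn^{6/7}L))$ tests. It also computes at most $|\cI|$ directions and one regression. The bounds on size and time follow from those on $K$ and $\ln Q$.

\medskip
\textbf{Correctness.}
By Lemma~\ref{lem:witness} and a union bound over the at most $Q$ calls, with probability at least $0.98$ every cell that reaches Step 3 is regular. Fix random choices for which this holds, and fix a concept $c$ with vectors $w_1,\dots,w_k$.

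We select a \emph{reference tree} for $c$ from the recursion, starting at the root. In Steps 1 and 2 we follow the algorithm. In Step 3 we take candidate (a) if $j=0$ or if all the $w_i$ are settled. Otherwise we pick an unsettled $w_i$ and take the direction given by Lemma~\ref{lem:direction}. Step 3 always keeps a best candidate, so by induction the output makes no more mistakes on $S$ than the reference tree. We bound the total mass of the leaves of the reference tree to which Lemma~\ref{lem:leaf} might not apply. They are of two kinds.

\emph{Leaves with $j=0$.} Consider the potential
\[
\Xi(C)=\sum_{i=1}^k\ln\big(1+\sigma_C^2(w_i)/\sigma_0^2\big)\in\big[0,\;k\ln(1+\sigma_0^{-2})\big].
\]
By the law of total variance and concavity, no partition increases the average of any term. At a slicing node, the chosen $w_i$ has $\sigma_C(w_i)\ge\sigma_0$. For $z\ge1$ and $\beta=\alpha^2/16$, we have $\ln(1+(1-\beta)z)\le\ln(1+z)-\beta/2$. So by Lemma~\ref{lem:direction} and concavity, the slicing lowers the average of $\Xi$ by at least $\alpha^2/32$.

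It follows that a uniform element of $S$ passes through at most $32k\ln(1+\sigma_0^{-2})/\alpha^2\le\eps J$ slicing nodes in expectation. By Markov's inequality, the leaves with $j=0$ have total mass at most $\eps$.

\emph{Leaves of mass below $e^{-K}$.} Let $C_*$ be the leaf reached by a uniform element of $S$. By the chain rule, $\E\ln(1/\mass(C_*))$ is the sum, over the cells $C$ that are partitioned, of $\mass(C)$ times the entropy of the partition.

A slicing has entropy at most $2\ln M$, and every path has at most $J$ slicings. So the slicings contribute at most $2J\ln M$. For the splits of Step 2 we use Lemma~\ref{lem:gain}. All gains are nonnegative, and the sum of $\mass(C)\cdot\gain(C)$ over all partitioned cells telescopes to at most $\Phi(S)\le n\ln(1+1/\xi)$. So these splits contribute at most $n\tau^{-2}\ln(1+1/\xi)\ln(e/p_0)$.

Altogether $\E\ln(1/\mass(C_*))\le\eps K$. By Markov's inequality, the leaves of mass below $e^{-K}$ have total mass at most $\eps$.

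In every other leaf $C$, all the $w_i$ are settled, and Lemma~\ref{lem:leaf} bounds the error by $\err_C^\gamma(c)+4\eps$. Averaging over the leaves, the reference tree has error at most $\err_S^\gamma(c)+6\eps$.
\end{proof}

\section{Generalization and Amplification of Success Probability}\label{sec:amplify}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may pad the examples with zero coordinates so that $n\ge\Lambda$. We may also decrease $\gamma$ to at most $1/n$. Neither change increases $\OPT_\gamma$, and their effect on the running time is absorbed in $C_{k,\eps}$.

The bound $T$ on the size of the tree in Theorem~\ref{thm:erm} does not depend on $|S|$. Draw a sample $S$ of the size that Fact~\ref{fact:uc} requires for this $T$, and run Algorithm~\ref{alg:fit} on it. This takes time $\exp(\Lambda^{O(1)}n^{6/7}L^2)$. Fix a concept $c$ with $\err_\cD^\gamma(c)\le\OPT_\gamma+\eps$. By Hoeffding's inequality, $\err_S^\gamma(c)\le\err_\cD^\gamma(c)+\eps$ with probability at least $0.9$. So with probability at least $0.7$, the output $h$ satisfies
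\begin{align*}
\err_\cD(h)&\le\err_S(h)+\eps&&\text{by Fact~\ref{fact:uc}}\\
&\le\err_S^\gamma(c)+7\eps&&\text{by Theorem~\ref{thm:erm}}\\
&\le\OPT_\gamma+9\eps&&\text{by the choice of $c$.}
\end{align*}

Repeat this $\lceil\ln(2/\delta)\rceil$ times independently. With probability at least $1-\delta/2$, some run succeeds. Evaluate the resulting trees on $O(\eps^{-2}\ln(2/\delta))$ fresh examples, and output the best one. By Hoeffding's inequality and a union bound, with probability at least $1-\delta/2$ all the estimates are within $\eps$ of the true errors. The output then has error at most $\OPT_\gamma+11\eps$. Replacing $\eps$ by $\eps/11$ and recalling that $\ln\Lambda=O(d\ln d)$ completes the proof.
\end{proof}

\end{document}
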